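\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,tikz}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\kL}{\mathcal{L}}
\newcommand{\kH}{\mathcal{H}}
\newcommand{\kP}{\mathcal{P}}
\newcommand{\kQ}{\mathcal{Q}}
\newcommand{\kS}{\mathcal{S}}
\newcommand{\kN}{\mathcal{N}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\gr}{gr}

\begin{document}

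\title{Existence of large sets and resolutions of $q$-Steiner systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Baranyai's theorem arranges the $k$-subsets of an $n$-set into parallel classes whenever $k$ divides $n$. Its $q$-analogue asks for a partition of the $k$-dimensional subspaces of $\FF_q^n$ into spreads. We prove that such a partition exists for every $q$, every $k$ and every sufficiently large multiple $n$ of $k$. More generally, we show that for large $n$ the divisibility conditions suffice for the existence of large sets of subspace designs, of resolvable $q$-Steiner systems, and of nested chains of large sets. In the language of $q$-matroids, the Grassmannian splits into the hyperplane families of $q$-perfect matroid designs, and these can be chosen to split again, one rank at a time, down to rank two.
\end{abstract}

\maketitle

\section{Introduction}

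A $q$-Steiner system $S_q(t,k,n)$ is a family of $k$-dimensional subspaces of $\FF_q^n$ that covers every $t$-dimensional subspace exactly once. For $t=1$ it is a \emph{spread}. These systems are one of the motivations for the study of $q$-matroids. Each of them gives a \emph{$q$-perfect matroid design} \cite{BCIJS}, and under the cryptomorphisms of Byrne, Ceria and Jurrius \cite{BCJ} its blocks are the hyperplanes of that $q$-matroid. The worked example in \cite[Section 3]{BCJ} is the $q$-matroid of a spread. The first nontrivial $q$-Steiner system with $t\geq2$ was found in \cite{BEOVW}, and Keevash, Sah and Sawhney \cite{KSS} proved that they exist for all large $n$ that satisfy the divisibility conditions.

In classical design theory, the existence problem comes with a family of partition problems, which go back to Kirkman and Sylvester. One asks whether the $k$-subsets of an $n$-set can be partitioned into Steiner systems, and whether a Steiner system can be partitioned into parallel classes. Baranyai \cite{Bar} partitioned the $k$-subsets into parallel classes for every multiple $n$ of $k$. Keevash \cite{KeeII} solved the general problems for large $n$.

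Much less has been known for subspaces. A partition of the $k$-dimensional subspaces of $\FF_q^n$ into spreads is called a \emph{parallelism}, and its existence has been studied since the 1970s; see the survey \cite{ES}. For $k=2$, parallelisms exist when $n$ is a power of $2$ \cite{Den,Beu}, and for all even $n$ when $q=2$ \cite{Bak} or $q\in\{3,4,8,16\}$ \cite{XF}. For $n>k\geq3$, the only examples of which we are aware have $(q,k,n)=(2,3,6)$ \cite{Sar}. Partitions into a small number of subspace designs of large index are constructed in \cite{BKKL}. We know of no earlier partition into $q$-Steiner systems with $2\leq t<k<n$.

Here we solve these partition problems for all sufficiently large $n$. The main result is Theorem \ref{th:main}. It implies that, for fixed $q$ and $k$ and for $n\geq n_0(q,k)$, the following hold.
\begin{itemize}
\item A parallelism exists if and only if $k$ divides $n$.
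\item For any $t$ and $\lambda$, the $k$-dimensional subspaces can be partitioned into $t$-designs of index $\lambda$ if and only if the divisibility conditions hold.
\item An $S_q(t,k,n)$ that is a disjoint union of spreads exists if and only if the divisibility conditions hold.
\item If $n\equiv k$ modulo $\mathrm{lcm}(1,\ldots,k)$, then the $k$-dimensional subspaces can be partitioned into systems $S_q(k-1,k,n)$, each of these into systems $S_q(k-2,k,n)$, and so on down to spreads.
\end{itemize}

\begin{figure}[ht]
\begin{tikzpicture}[xscale=1.1,every node/.style={font=\small}]
\node (res) at (0,0) {Reserve};
\node (sig) at (4,0) {Signed tilings};
\node (abs) at (8,0) {Absorber};
\node (exc) at (8,1.6) {Exchange};
\node (app) at (8,-1.6) {Approximate tiling};
\node (fin) at (12,-1.6) {Resolution};
\draw[->] (res) -- node[above] {Cor.~\ref{cor:signed}} (sig);
\draw[->] (sig) -- node[above] {Thm.~\ref{th:absorber}} (abs);
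\draw[->] (exc) -- node[right] {Thm.~\ref{th:exchange}} (abs);
\draw[->] (abs) -- node[left] {Thm.~\ref{th:approx}} (app);
\draw[->] (app) -- node[below] {Thm.~\ref{th:main}} (fin);
\draw[->] (abs) -- (fin);
\end{tikzpicture}
\caption{Steps of the Proof}\label{fig}
\end{figure}

The proof uses absorption, and its outline (Figure \ref{fig}) is that of the proofs of the existence of classical designs by Delcourt and Postle \cite{DP} and Keevash \cite{KeeShort}. From \cite{KeeShort} we also borrow reduction modulo a constant, the use of subgroup chains and randomly permuted copies, and the gluing of exchanges. Regularising with a fractional decomposition is due to Glock, K\"uhn, Lo and Osthus \cite{GKLO}. Exchanges and local decoding for subspaces appear in \cite{KSS}.

Two difficulties have to be overcome. The integer span of the blocks is much harder to describe for subspaces than for sets, and the levels of a nested partition are tied together by linear equations. We deal with the first by a voting argument that needs no description of the span (Theorem \ref{th:mod}), and with the second by integer flows (Lemma \ref{lem:level}). A single family of linearised polynomials then provides an exchange for all levels at once.

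Section \ref{sec:prelim} contains the main statement and the results that we quote. In Section \ref{sec:tiles} we recast the problem as a tiling problem, and in Section \ref{sec:exchange} we construct the exchange. Sections \ref{sec:signed} and \ref{sec:absorber} build the absorber, and Section \ref{sec:approx} tiles nearly everything outside it. Section \ref{sec:final} completes the proof and derives the statements listed above.

\section{Preliminaries}\label{sec:prelim}

We write $E=\FF_q^n$ and $N=q^n$. An \emph{$i$-space} is a subspace of dimension $i$, the set of $i$-spaces of a vector space $U$ is $\kL_i(U)$, and $\qb{n}{i}=|\kL_i(E)|$. The norm $\|\cdot\|$ is the maximum norm. We identify a set or multiset with its vector of multiplicities.

\begin{Definition}
Let $1\leq t\leq k$. A \textbf{$t$-$(n,k,\lambda)$ design} is a subset of $\kL_k(E)$ such that each $t$-space lies in exactly $\lambda$ of its members. For $\lambda=1$ it is a \textbf{$q$-Steiner system} $S_q(t,k,n)$. A \textbf{large set} is a partition of $\kL_k(E)$ into $t$-$(n,k,\lambda)$ designs. The pair $(t,\lambda)$ is \textbf{admissible} if
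\[ \lambda\qb{n-i}{t-i}\Big/\qb{k-i}{t-i}\in\ZZ\qquad\text{for }0\leq i\leq t. \]
\end{Definition}

The displayed number counts the blocks through an $i$-space, so admissibility is necessary for a design to exist.

\begin{Definition}
A \textbf{type} consists of integers $k=t_0>t_1>\cdots>t_s\geq1$, with $s\geq1$, and positive integers $\lambda_0=1,\lambda_1,\ldots,\lambda_s$. A \textbf{resolution} of this type is a sequence $\kP_0,\ldots,\kP_s$ of partitions of $\kL_k(E)$, each refining the previous one, such that every class of $\kP_j$ is a $t_j$-$(n,k,\lambda_j)$ design. The \textbf{divisibility conditions} for the type are the following.
\begin{itemize}
\item[(A1)] Each pair $(t_j,\lambda_j)$ is admissible.
\item[(A2)] For $1\leq j\leq s$, the number
$\displaystyle d_j:=\frac{\lambda_{j-1}}{\lambda_j}\qb{n-t_j}{t_{j-1}-t_j}\Big/\qb{k-t_j}{t_{j-1}-t_j}$
is an integer.
\end{itemize}
\end{Definition}

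Both conditions are necessary, because $d_j$ is the number of classes of $\kP_j$ inside a class of $\kP_{j-1}$. If all $\lambda_j$ equal $1$, then (A1) implies (A2). Our aim is to prove sufficiency.

\begin{Theorem}\label{th:main}
For every prime power $q$ and every type there is an $n_0$ such that, for $n\geq n_0$, a resolution of that type exists if and only if (A1) and (A2) hold.
\end{Theorem}

Let $W_t:\RR^{\kL_k(U)}\to\RR^{\kL_t(U)}$ be the linear map that sends a $k$-space to the sum of its $t$-spaces. We quote two facts about it. The first is due to Kantor \cite{Kan}. The second is due to Ray-Chaudhuri and Singhi \cite{RS}, and also follows from the main theorem of \cite{KSS}.

\begin{Theorem}\label{th:inclusion}
Fix $q$, $\lambda$ and $1\leq t<k$.
\begin{enumerate}
\item If $\dim U=k+t$, then $W_t$ is surjective over $\mathbb{Q}$.
\item If $n$ is large and $(t,\lambda)$ is admissible, then some $\Phi\in\ZZ^{\kL_k(E)}$ satisfies $W_t\Phi=\lambda\mathbf{1}$.
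\end{enumerate}
\end{Theorem}

By (1), there is a positive integer $\Delta=\Delta(q,k)$ with the following property. Whenever $T\subseteq U$ have dimensions $t<k$ and $k+t$, there is a vector $\delta_{T,U}\in\ZZ^{\kL_k(U)}$, of norm bounded in terms of $q$ and $k$, such that
\begin{equation}\label{eq:decoder}
W_t\,\delta_{T,U}=\Delta\cdot T.
\end{equation}

We need two standard tail bounds. The first is Markov's inequality applied to $\exp(\sum Z_i/c)$, and the second is from \cite{McD}.

\begin{Lemma}\label{lem:tails}
\begin{enumerate}
\item Let $Z_1,Z_2,\ldots\in[0,c]$ be finitely many random variables, revealed in order. If their expectations conditional on the past always sum to at most $\nu$, then $\Pr(\sum Z_i\geq2\nu)\leq\exp(-\nu/(4c))$.
\item Let $Z$ be a function of independent variables that changes by at most $c_i$ when the $i$th variable is changed. Then $\Pr(|Z-\mathbb{E}Z|\geq x)\leq2\exp(-2x^2/\sum c_i^2)$.
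\end{enumerate}
\end{Lemma}

The last tool is a theorem of Ehard, Glock and Joos \cite{EGJ}.

\begin{Theorem}\label{th:nibble}
Let $b\geq2$, $0<\gamma<1$ and $\varepsilon=\gamma/(50b^2)$, and let $\Lambda$ be sufficiently large. Consider a $b$-uniform hypergraph with at most $\exp(\Lambda^{\varepsilon^2})$ edges, in which each vertex lies in at most $\Lambda$ edges and each pair of vertices in at most $\Lambda^{1-\gamma}$. Take at most $\exp(\Lambda^{\varepsilon^2})$ nonnegative weight functions on the edges, each with total weight at least $\Lambda^{1+\gamma}$ times its maximum. Then there is a matching that carries a proportion $(1\pm\Lambda^{-\varepsilon})/\Lambda$ of the total weight of each function.
\end{Theorem}

\section{Cells and Tiles}\label{sec:tiles}

Until the end of the proof of Theorem \ref{th:main}, we fix $q$ and a type, and we let $n$ be large and satisfy (A1) and (A2). Asymptotic notation refers to $n\to\infty$. In particular $d_j=\Theta(N^{t_{j-1}-t_j})$.

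\begin{Definition}
A \textbf{frame} consists of a finite rooted tree of height at most $s$ and a finite-dimensional $\FF_q$-space. A \textbf{subframe} consists of a subtree containing the root and a subspace. An \textbf{embedding} of frames consists of an injection of trees that preserves the root and parents, and an injective linear map.

For a node $v$ of depth $j$ put $t(v)=t_j$. A \textbf{site} is a pair $(v,S)$ of a node and a subspace, and its depth is that of $v$. We say that $(v,S)$ is \textbf{contained} in $(v',S')$ if $v$ is on the path from the root to $v'$ and $S\subseteq S'$. The site $(v,S)$ is
\begin{itemize}
\item a \textbf{face} if $\dim S<t(v)$,
\item a \textbf{cell} if $\dim S=t(v)$,
\item a \textbf{tile} if $v$ has depth $s$ and $\dim S=k$.
\end{itemize}
A site $x=(v,S)$ spans a subframe $\langle x\rangle$, formed by the path to $v$ and the space $S$. The \textbf{trace} of $x$ on a subframe is the largest site of that subframe contained in $x$.
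\end{Definition}

The trace of a cell is either the cell itself or a face. Each tile contains $b:=\sum_{j=0}^s\qb{k}{t_j}$ cells and is determined by them. We regard a tile as the set of its cells when we speak of disjoint tiles or of unions of tiles.

Let $\Gamma$ be the tree of height $s$ in which every node of depth $j-1$ has $d_j$ children, and let $\sE=(\Gamma,E)$. Sites belong to $\sE$ unless another frame is named. The group $\mathrm{Aut}(\sE)=\mathrm{Aut}(\Gamma)\times\mathrm{GL}(E)$ is transitive on the tiles and on the cells of each depth. Put $D=N^{k-t_s}$. There are $\Theta(N^k)$ cells of each depth and $\Theta(N^kD)$ tiles, and each cell lies in $\Theta(D)$ tiles.

\begin{Definition}
Let $\partial$ be the linear map that sends a tile to the sum of its cells, and let $J$ be a real vector indexed by the cells. A \textbf{signed tiling} of $J$ is an integer vector $\Phi$ with $\partial\Phi=J$. It is a \textbf{tiling} if $\Phi\geq0$. We call $J$ \textbf{divisible} if it has a signed tiling. We call $J$ \textbf{balanced} if
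\begin{equation}\label{eq:balance}
\sum_{T'\supseteq T}J(u,T')=\qb{k-t_j}{t_{j-1}-t_j}\sum_{v\text{ child of }u}J(v,T)
\end{equation}
for all $1\leq j\leq s$, all nodes $u$ of depth $j-1$ and all $t_j$-spaces $T$. Finally, $\mm$ is the vector equal to $\lambda_j$ on the cells of depth $j$.
\end{Definition}

\begin{Lemma}\label{lem:translate}
\begin{enumerate}
\item A tiling of $\mm$ yields a resolution.
\item Every vector in the image of $\partial$ is balanced.
\item The vector $\mm$ is divisible.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Since $\lambda_0=1$, a tiling of $\mm$ pairs each $k$-space with exactly one leaf. The $k$-spaces paired with the leaves descending from a given node of depth $j$ form a $t_j$-$(n,k,\lambda_j)$ design. These designs are the classes of $\kP_j$.

(2) For the boundary of a tile, both sides of \eqref{eq:balance} equal $\qb{k-t_j}{t_{j-1}-t_j}$ if the tile contains $(u,T)$, and both vanish otherwise.

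(3) We give each node $v$ of depth $j$ a vector $\Phi_v\in\ZZ^{\kL_k(E)}$ with $W_{t_j}\Phi_v=\lambda_j\mathbf{1}$, starting with $\mathbf{1}$ at the root. If $u$ has depth $j-1$, double counting gives $W_{t_j}\Phi_u=d_j\lambda_j\mathbf{1}$. Give all children of $u$ but one the vector of Theorem \ref{th:inclusion}(2), and choose the last vector so that the children sum to $\Phi_u$. Then $\Phi(\ell,X):=\Phi_\ell(X)$ is a signed tiling of $\mm$.
\end{proof}

\begin{Definition}
The \textbf{star} $\st(f)$ of a face $f$ is the set of cells containing $f$. A set $G$ of cells is \textbf{$\eta$-sparse} if $|G\cap\st(f)|\leq\eta|\st(f)|$ for every face $f$.
\end{Definition}

Let $f=(v,S)$. Each depth $j$ that occurs in $\st(f)$ contributes $\Theta(N^{t(v)-t_j}\cdot N^{t_j-\dim S})$ cells. Hence $|\st(f)|=\Theta(N^{t(v)-\dim S})=\Omega(N)$. The numbers of faces, cells and tiles are polynomial in $N$, so we may take union bounds over them for events of probability $\exp(-N^{\Omega(1)})$. We do so without further comment.

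\begin{Lemma}\label{lem:uniform}
Let $\sF^0\subseteq\sF$ be frames of bounded size, and let $h$ be a cell of $\sF$ outside $\sF^0$, with trace $f$ on $\sF^0$. Extend a given embedding $\iota:\sF^0\to\sE$ to $\sF$ uniformly at random. Then $\iota(h)$ lies in $\st(\iota(f))$, and it takes each value with probability $O(1/|\st(\iota(f))|)$.
\end{Lemma}

\begin{proof}
Let $h$ have depth $j$ and let $f=(v,S)$. The cell $\iota(h)$ has trace $\iota(f)$ on $\iota(\sF^0)$. There are $\Theta(N^{t(v)-t_j}\cdot N^{t_j-\dim S})$ cells of depth $j$ with this trace. The pointwise stabiliser of $\iota(\sF^0)$ is transitive on them, so they are equally likely.
\end{proof}

Take $\sF^0$ and $\sF$ to be spanned by a cell and by a tile containing it. The image of the tile is then uniform among the tiles through the image of the cell, and we obtain the following.

\begin{Corollary}\label{cor:codegree}
Two distinct cells lie in $O(D/N)$ common tiles. If $G$ is $\eta$-sparse, then each cell $e$ lies in $O(\eta D)$ tiles that meet $G\setminus\{e\}$.
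\end{Corollary}

We will often have to place many small configurations without overlaps.

\begin{Definition}
A \textbf{task} consists of frames $\sF^0\subseteq\sF$ of bounded size, an embedding $\iota:\sF^0\to\sE$, a set of \textbf{old} cells in $\sF^0$, and a set of \textbf{new} cells in $\sF$ outside $\sF^0$. We require that the trace on $\sF^0$ of each new cell is contained in an old cell.
\end{Definition}

\begin{Lemma}\label{lem:embed}
Let $G$ be $\eta$-sparse, where $\eta\geq N^{-1/2}$, and let $M\geq1$. Take a sequence of tasks whose old cells are all mapped into $G$, such that each cell is the image of an old cell in at most $M$ tasks. Suppose that in each task a proportion at least $\omega$ of the extensions of $\iota$ to $\sF$ are permitted. The permitted set may depend on the extensions chosen for earlier tasks.

If $\eta M=o(\omega^2)$, then we can choose permitted extensions so that the images of all new cells are distinct, lie outside $G$, and form an $O(\eta M/\omega)$-sparse set.
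\end{Lemma}

\begin{proof}
Treat the tasks in order. Let $B$ be the set of images of new cells so far, and stop if $B$ is no longer $(C\eta M/\omega)$-sparse, for a constant $C$ to be chosen. Until then, Lemma \ref{lem:uniform} shows that a proportion $O(C\eta M/\omega)=o(\omega)$ of all extensions send a new cell into $G\cup B$. Choose uniformly among the permitted extensions that do not. They form a proportion at least $\omega/2$ of all extensions.

Fix a cell $e$. Given the past, the probability that a task adds $e$ to $B$ is $O(1/\omega)\sum_f1/|\st(f)|$. The sum is over the faces $f$ of $e$ that are contained in the image of an old cell of that task. A face $f$ has this property for at most $\eta M|\st(f)|$ tasks, and $e$ contains $O(1)$ faces. So these probabilities sum to at most $C_1\eta M/\omega$, where $C_1$ does not depend on $C$.

Take $C=2C_1$. By Lemma \ref{lem:tails}(1), a given star causes the process to stop with probability $\exp(-\Omega(N^{1/2}))$. Hence the process succeeds with high probability.
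\end{proof}

\section{An Exchange from Linearised Polynomials}\label{sec:exchange}

In this section we construct a set of cells of bounded size with two tilings in general position. Let $V=\FF_{q^k}$. For an $\FF_q$-linear map $p:V\to V$, let $\gr(p)=\{(x,p(x)):x\in V\}$, which is a $k$-space of $V\oplus V$. Graphs of linearised polynomials are familiar from the subspace codes of \cite{KK}. For $a\in V^k$ put
\[ p_a(x)=a_1x^q+a_2x^{q^2}+\cdots+a_kx^{q^k}. \]
Regard $V^t$ as the set of $a\in V^k$ with $a_i=0$ for $i>t$. Form the tree whose nodes of depth $j$ are the cosets of $V^{t_j}$ in $V^k$, with each coset a child of the coset containing it. Let $\ell(a)$ be the leaf containing $a$. This tree and the space $V\oplus V$ form a frame $\sF_*$, in which we define two families of tiles:
\[ \Upsilon^+=\{(\ell(a),\gr(p_a)):a\in V^k\},\qquad \Upsilon^-=\{(\ell(a),\gr(x+p_a)):a\in V^k\}. \]
We call $Q_*=(\ell(0),V\oplus0)\in\Upsilon^+$ the \emph{centre}.

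\begin{Lemma}\label{lem:basic}
The families $\Upsilon^+$ and $\Upsilon^-$ are partitions of the same set of cells. For each cell $e$ of $Q_*$, the tile of $\Upsilon^-$ containing $e$ has trace $e$ on $\langle Q_*\rangle$.
\end{Lemma}

\begin{proof}
If $0\neq a\in V^t$, then $p_a$ is the $q$th power of a nonzero polynomial of degree at most $q^{t-1}$, so it does not vanish on any $t$-space $T\subseteq V$. Comparing cardinalities, the map $a\mapsto p_a|_T$ is a bijection from any coset of $V^t$ onto $\mathrm{Hom}_{\FF_q}(T,V)$. The same then holds for $a\mapsto(x+p_a)|_T$. Thus each family covers every cell whose subspace meets $0\oplus V$ trivially exactly once, and covers no other cell.

Let $e=(V^{t_j},T\oplus0)$. The tile of $\Upsilon^-$ containing $e$ has $a\in V^{t_j}$, and $x+p_a$ vanishes on $T$. This polynomial is nonzero and has degree at most $q^{t_j}$. Hence its set of roots is exactly $T$, and $a_{t_j}\neq0$. So its graph meets $V\oplus0$ in $T\oplus0$, and $V^{t_j}$ is the last common node of the paths to $\ell(a)$ and $\ell(0)$.
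\end{proof}

\begin{Example}
Let $q=k=2$, $s=1$ and $t_1=1$. Then $p_a(x)=a_1x^2+a_2x$ on $\FF_4$, and the four leaves are labelled by $a_2$. The graphs are the $16$ lines of $\mathrm{PG}(3,2)$ skew to a fixed line, and $\Upsilon^+$ sorts them into four classes of four disjoint lines. The family $\Upsilon^-$ moves each class from the leaf $a_2$ to the leaf $a_2+1$. In particular the line $V\oplus0$ moves to the leaf $1$. Its point $(y,0)$ is then covered at the leaf $0$ by the graph of $x+y^{-1}x^2$.
\end{Example}

\begin{Definition}
A \textbf{flower} consists of a tile $Q=(\ell,X)$, its \textbf{centre}, and for each cell $e=(v_e,T_e)$ of $Q$ a \textbf{petal}, which is a tile $P_e=(\ell_e,T_e\oplus Y_e)$ containing $e$. The \textbf{stem} of $P_e$ is the set of nodes strictly after $v_e$ on the path to $\ell_e$. We require the following.
\begin{itemize}
\item[(Fl1)] The sum $X+\sum_eY_e$ is direct.
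\item[(Fl2)] The stems are pairwise disjoint and avoid the path to $\ell$.
\end{itemize}
\end{Definition}

Given two flowers, any isomorphism between the subframes spanned by their centres extends to an isomorphism between the subframes spanned by the flowers, taking petals to petals.

\begin{Theorem}\label{th:exchange}
There are a frame $\sF$ of bounded size and two partitions $\Omega^+,\Omega^-$ of one set of its cells into tiles, with the following properties.
\begin{itemize}
\item[(E1)] There is a flower with centre $Q_*\in\Omega^+$ and petals $P_e\in\Omega^-$.
\item[(E2)] Let $\sF^0$ be the subframe spanned by this flower. Every cell of $\bigcup\Omega^+$ that is in no petal lies outside $\sF^0$, and its trace on $\sF^0$ is contained in a cell of a petal.
\end{itemize}
\end{Theorem}

\begin{proof}
Write $Q_*=(\ell,X)$. For each cell $e=(v_e,T_e)$ of $Q_*$, let $P'_e=(\ell'_e,X'_e)$ be the tile of $\Upsilon^-$ containing $e$. These tiles are distinct by Lemma \ref{lem:basic}. Take a copy $(\sF_e,\Upsilon_e^\pm)$ of $(\sF_*,\Upsilon^\pm)$, and attach it to $\sF_*$ by identifying its centre with $P'_e$, making no further identifications. The resulting frame $\sF$ has the space $V^2\oplus\bigoplus_eU_e$, in which $\sF_e$ has the space $X'_e\oplus U_e$. Put
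\[ \Omega^+=\Upsilon^+\cup\bigcup_e\big(\Upsilon_e^+\setminus\{P'_e\}\big),\qquad \Omega^-=\big(\Upsilon^-\setminus\{P'_e:e\in Q_*\}\big)\cup\bigcup_e\Upsilon_e^-. \]
Then $\partial\Omega^+=\partial\Omega^-$. A cell of $\sF_e$ that lies in $\sF_*$ or in another copy is a cell of $P'_e$. So the tiles of $\Omega^+$ are pairwise disjoint, and hence so are those of $\Omega^-$.

Let $P_e$ be the tile of $\Upsilon_e^-$ containing $e$. By Lemma \ref{lem:basic}, its trace on $\langle P'_e\rangle$ is $e$. Its stem therefore lies outside $\sF_*$, and we may choose $U_e$ so that the space of $P_e$ is $T_e\oplus Y_e$ with $Y_e\subseteq U_e$. This proves (E1).

The space of $\sF^0$ is $X\oplus\bigoplus_eY_e$. It meets $V^2$ in $X$, and it meets $X'_e\oplus U_e$ in $(X\cap X'_e)\oplus Y_e=T_e\oplus Y_e$. The paths to $\ell$ and $\ell'_e$ have last common node $v_e$, so the trees intersect in the same way. Thus
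\[ \sF^0\cap\sF_*=\langle Q_*\rangle,\qquad\sF^0\cap\sF_e=\langle P_e\rangle. \]
Every cell of $\bigcup\Omega^+$ lies in $\sF_*$ or in some $\sF_e$, so its trace on $\sF^0$ is contained in $Q_*$ or in a petal. A face of a tile is contained in a cell of that tile, and every cell of $Q_*$ is a cell of a petal. This gives (E2).
\end{proof}

\section{Reserves and Signed Tilings}\label{sec:signed}

We now choose a sparse set $R$ of cells and a small family of tiles that supports a signed tiling of every divisible subset of $R$. Put
\[ \varepsilon=\frac1{50kb^2},\qquad\theta=N^{-\varepsilon/(2b)},\qquad\mu=N^\beta, \]
where $\beta>0$ is a small constant. We write $x\lesssim y$ if $x\leq\mu^Cy$ for all large $n$, with an exponent $C$ that does not depend on $\beta$. For example $\log N\lesssim1$, and every constant is $\lesssim1$, even one that depends on $\beta$. Only finitely many exponents $C$ occur below. We fix $\beta$ so small that $\mu^C\leq\theta^{-1/2}$ for all of them.

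\begin{Definition}
A set of cells is \textbf{thin} if it is $\eta$-sparse with $\eta\lesssim\theta$. A family of tiles, possibly with repetitions, is \textbf{thin} if its union is thin and each cell lies in $\lesssim1$ of its members.
\end{Definition}

Lemma \ref{lem:embed} applies whenever $G$ is thin, $M\lesssim1$ and $\omega\geq1/2$. The images of the new cells then form a thin set.

\begin{Lemma}\label{lem:reserve}
Let $K$ contain each cell $e$ independently with probability $\theta\,\mm(e)$. With high probability the following hold.
\begin{itemize}
\item[(K1)] $K$ is $O(\theta)$-sparse.
\item[(K2)] Each cell $e$ lies in $\Omega(\theta^{b-1}D)$ tiles $Q$ with $Q\setminus\{e\}\subseteq K$.
\item[(K3)] Each cell $e$ lies in $O(\theta^{b-2}D)$ tiles $Q$ with $|Q\setminus(K\cup\{e\})|\leq1$.
\item[(K4)] For $J=K$, the two sides of each equation \eqref{eq:balance} differ by $O(d_jN^{-1/3})$.
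\end{itemize}
\end{Lemma}

\begin{proof}
Lemma \ref{lem:tails}(1) gives (K1). The counts in (K2) and (K3) have expectations of the stated orders. Changing the status of a cell $e'\neq e$ alters them by at most the number $c_{e'}$ of tiles through $e$ and $e'$. We have $\sum c_{e'}=O(D)$, so $\sum c_{e'}^2=O(D^2/N)$ by Corollary \ref{cor:codegree}. By Lemma \ref{lem:tails}(2), the counts are within $DN^{-1/3}=o(\theta^bD)$ of their expectations. Finally, the expectation $\theta\mm$ of $K$ is balanced, and each side of \eqref{eq:balance} is a sum of $\Theta(d_j)=\Omega(N)$ independent bounded terms. So Lemma \ref{lem:tails}(2) also gives (K4).
\end{proof}

We call a set satisfying (K1)--(K4) a \textbf{reserve}.

\subsection{Signed tilings modulo a constant}

\begin{Lemma}\label{lem:retract}
Let $K$ be a reserve. We can choose a tile $\phi(e)$ through each cell $e$ so that $\phi(e)\setminus\{e\}\subseteq K$, and so that each cell lies in $\phi(e)$ for $O(1/\theta)$ cells $e$.
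\end{Lemma}

\begin{proof}
Choose the tiles $\phi(e)$ independently and uniformly among those counted in (K2). Fix a cell $e'$. By (K3), there are $O(\theta^{b-2}D)$ pairs $(e,Q)$ such that $e\neq e'$, $e'\in Q$ and $Q$ is a candidate for $\phi(e)$. So the expected number of $e$ with $e'\in\phi(e)$ is $O(1/\theta)$. Now apply Lemma \ref{lem:tails}(1).
\end{proof}

The next statement is an instance of the sampling lemma of \cite{GW}.

\begin{Lemma}\label{lem:sampling}
Let $(x_a)_{a\in I}$ be a finite family in a finite abelian group $H$, and let $S$ contain each $a\in I$ independently with probability $p$. The expected number of $a\in I$ with $x_a\notin\langle x_{a'}:a'\in S\rangle$ is at most $p^{-1}\log_2|H|$.
\end{Lemma}

\begin{proof}
Call $a$ \emph{exceptional} if $x_a\notin\langle x_{a'}:a'\in S\setminus\{a\}\rangle$. Every index counted in the lemma is exceptional. Adjoining the exceptional members of $S$ one at a time gives a strictly increasing chain of subgroups, so there are at most $\log_2|H|$ of them. Being exceptional is independent of belonging to $S$. Hence $p$ times the expected number of exceptional indices is at most $\log_2|H|$.
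\end{proof}

\begin{Theorem}\label{th:mod}
There are a reserve $R$ and a thin family $\kQ_0$ of tiles such that every divisible vector supported on $R$ is congruent modulo $\Delta^{s+1}$ to $\partial\Phi$, for some integer vector $\Phi$ supported on $\kQ_0$.
\end{Theorem}

\begin{proof}
Throughout this proof, vectors have entries in $\ZZ/\Delta^{s+1}\ZZ$. Put $z=\lceil3k/\beta\rceil$ and $r=(2b+1)z$. Fix $K$ and $\phi$ as in Lemma \ref{lem:retract}, and make the following independent random choices:
\begin{itemize}
\item a set $R$ distributed as in Lemma \ref{lem:reserve};
\item for $1\leq i\leq r$, a uniform element $g_i$ of $\mathrm{Aut}(\sE)$;
\item for $1\leq i\leq r$, a set $\kS_i$ containing each tile independently with probability $\theta\mu/D$;
\item for $1\leq i<j\leq r$, a set $B_{ij}=B_{ji}$ containing each cell independently with probability $\theta\mu$.
\end{itemize}
Let $K_i=g_iK$ and $\phi_i=g_i\phi g_i^{-1}$. Define a linear map $\pi_i$ by $\pi_i(e)=e-\partial\phi_i(e)$. Its values are supported on $K_i$, which has $O(\theta N^k)$ cells. Let $G_i$ be the union of $R$, the tiles in $\kS_i$, and the sets $B_{ij}$ with $j\neq i$. We take
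\[ \kQ_0=\bigcup_{i=1}^r\big(\kS_i\cup\{\phi_i(e):e\in G_i\}\big). \]

We first check that $\kQ_0$ is thin with high probability. Condition on the $g_i$. For a set $B$ of cells, $|B\cap G_i|$ is at most a sum of independent variables in $[0,b]$ with total expectation $O(\theta\mu|B|)$. Taking $B$ to be a star in Lemma \ref{lem:tails}(1) shows that $G_i$ is $O(\theta\mu)$-sparse. Taking $B=\{e:e'\in\phi_i(e)\}$, which has size $O(1/\theta)$, shows that each cell $e'$ lies in $O(\mu)$ of the tiles $\phi_i(e)$ with $e\in G_i$. The same lemma shows that each cell lies in $O(\mu)$ tiles of $\kS_i$. Since $\bigcup\kQ_0\subseteq\bigcup_i(K_i\cup G_i)$, the family is thin.

Say that an index $i$ \emph{fails} at a tile $Q$ if
\[ \pi_i\partial Q\notin\langle\pi_i\partial Q':Q'\in\kS_i\rangle, \]
and that a pair $\{i,j\}$ \emph{fails} at a cell $e$ if
\[ (\pi_i-\pi_j)e\notin\langle(\pi_i-\pi_j)e':e'\in B_{ij}\rangle. \]
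Given the $g_i$, apply Lemma \ref{lem:sampling} in the groups of vectors supported on $K_i$ and on $K_i\cup K_j$. In expectation, $i$ fails at $O(N^kD/\mu)$ tiles and $\{i,j\}$ fails at $O(N^k/\mu)$ cells. The joint distribution of all our choices is invariant under $\mathrm{Aut}(\sE)$. So the probability of failure is constant on the tiles and on the cells of each depth. It is therefore $O(1/\mu)$ at every tile and at every cell.

Failures that involve disjoint sets of indices are independent. There are $O(N^{2k})$ tiles and cells, and $\mu^{-z}\leq N^{-3k}$. So with high probability fewer than $z$ indices fail at each tile, and no $z$ disjoint pairs fail at any one cell. Fix an outcome for which this holds, $\kQ_0$ is thin and $R$ is a reserve. For each cell $e$, let $I_e$ be the union of a maximal family of disjoint pairs that fail at $e$. Then $|I_e|<2z$, and no pair disjoint from $I_e$ fails at $e$.

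Let $H$ be the group generated by the vectors $\partial Q$ with $Q\in\kQ_0$. For $e\in G_i$ we have $\pi_ie\equiv e$ modulo $H$. It follows that $\pi_i\partial Q'\in H$ for $Q'\in\kS_i$, and that $(\pi_i-\pi_j)e'\in H$ for $e'\in B_{ij}$. Consequently the coset
\[ \pi(e):=\pi_ie+H\qquad(i\notin I_e) \]
does not depend on $i$. Extend $\pi$ linearly.

Given any tile $Q$, the choice of $r$ leaves an index $i$ that does not fail at $Q$ and lies in no $I_e$ with $e\in Q$. Then $\pi(\partial Q)=\pi_i\partial Q+H=H$. So $\pi$ vanishes on every divisible vector. On the other hand $R\subseteq G_i$ for all $i$, so $\pi(J)=J+H$ whenever $J$ is supported on $R$. A divisible vector supported on $R$ therefore lies in $H$.
\end{proof}

We keep this reserve $R$ for the rest of the proof.

\subsection{Signed tilings over the integers}

The multiples of $\Delta^{s+1}$ are removed one depth at a time.

\begin{Lemma}\label{lem:level}
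Let $0\leq j\leq s$ and let $G$ be a thin set of cells. There is a thin family $\kQ$ of tiles with the following property. If $J$ is a balanced integer vector supported on $G$ that vanishes at depths less than $j$, then there is an integer vector $\Phi$ supported on $\kQ$ such that $\|\Phi\|=O(\|J\|)$ and $\Delta J-\partial\Phi$ vanishes at depths at most $j$.
\end{Lemma}

\begin{proof}
Suppose that $j=0$. By Lemma \ref{lem:embed}, we can extend each cell $e\in G$ of depth $0$ to a tile so that these tiles form a thin family. Here $e$ is the old cell and the other cells of the tile are new. Give this tile the coefficient $\Delta J(e)$.

Now let $j\geq1$. Fix a node $u$ of depth $j-1$ and a $t_j$-space $T$. Suppose that there are $a\geq1$ children $v$ of $u$ with $(v,T)\in G$, and label them by $\ZZ/a\ZZ$. Draw an arc from $x$ to $x+2^i$ for every $x$ and every $i\geq0$ with $2^i<a$. Each vertex lies on $O(\log N)$ arcs. By binary expansion and then by averaging over $x$, the number of arcs between a set $S$ of vertices and its complement is
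\[ \sum_i|S\mathbin{\triangle}(S+2^i)|\ \geq\ \max_x|S\mathbin{\triangle}(S+x)|\ \geq\ \frac{2|S|(a-|S|)}{a}\ \geq\ \min(|S|,a-|S|). \]
For $J$ as in the statement, \eqref{eq:balance} gives $\sum_vJ(v,T)=0$. Hence $|\sum_{v\in S}J(v,T)|\leq\|J\|\min(|S|,a-|S|)$. By the max-flow min-cut theorem, there is an integer flow $y$ on the arcs, with values in $[-\|J\|,\|J\|]$, whose net outflow at each $v$ is $J(v,T)$.

The arcs do not depend on $J$. For each $(u,T)$ and each arc $vv'$ we form a task. The frame $\sF^0$ consists of $T$ and the paths to $v$ and $v'$. Its only cells are $(v,T)$ and $(v',T)$, and these are the old cells. To obtain $\sF$, continue the two paths to nodes $\ell,\ell'$ of depth $s$, and enlarge $T$ to a space $U$ of dimension $k+t_j$. All other cells of $\sF$ are new. Every site of $\sF^0$ is contained in an old cell, so this is indeed a task.

Apply Lemma \ref{lem:embed} with $M=O(\log N)$, and let $\kQ$ consist of all tiles of the embedded frames. This family is thin, and different tasks share no tile. In each embedded frame consider the vector
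\[ \Phi_{vv'}=\sum_{X\in\kL_k(U)}\delta_{T,U}(X)\big((\ell,X)-(\ell',X)\big). \]
Its boundary vanishes at depths less than $j$, since $\ell$ and $\ell'$ have the same ancestors there. By \eqref{eq:decoder}, its boundary at depth $j$ is $\Delta((v,T)-(v',T))$. The sum of the vectors $y(vv')\Phi_{vv'}$ over all tasks is the required $\Phi$.
\end{proof}

\begin{Corollary}\label{cor:signed}
There is a thin family $\kQ$ of tiles, with repetitions, such that every divisible set $L\subseteq R$ equals $\partial\kQ^+-\partial\kQ^-$ for some subfamilies $\kQ^+,\kQ^-$ of $\kQ$.
\end{Corollary}

\begin{proof}
Apply Lemma \ref{lem:level} for $j=0,\ldots,s$ in turn. Each time, let $G$ be the union of $R$, the tiles of $\kQ_0$ and all tiles obtained so far. None of these choices depends on $L$.

By Theorem \ref{th:mod}, we have $L=\partial\Phi+\Delta^{s+1}J_0$, where $\Phi$ is supported on $\kQ_0$ and $0\leq\Phi<\Delta^{s+1}$. The vector $J_0$ is integral and balanced, and $\|J_0\|\lesssim1$. The lemma gives successive balanced vectors $J_{j+1}=\Delta J_j-\partial\Phi_j$, with $\|\Phi_j\|\lesssim1$, $\|J_{j+1}\|\lesssim1$ and $J_{s+1}=0$. Hence
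\[ L=\partial\Big(\Phi+\sum_{j=0}^s\Delta^{s-j}\Phi_j\Big). \]
The coefficients are bounded in absolute value by an integer $\kappa\lesssim1$ that does not depend on $L$. Let $\kQ$ contain $\kappa$ copies of every tile of $\kQ_0$ and of every tile supplied by the lemma.
\end{proof}

\section{Signed Tilings and Absorbers}\label{sec:absorber}

The goal of this section is to move all negative terms of these signed tilings into one fixed family of disjoint tiles. We use the equation $\partial\Omega^+=\partial\Omega^-$ of Theorem \ref{th:exchange} in two forms:
\begin{align}
\partial Q_*&=\partial\Omega^--\partial\big(\Omega^+\setminus\{Q_*\}\big),\label{eq:split}\\
\sum_e\partial P_e-\partial Q_*&=\partial\big(\Omega^+\setminus\{Q_*\}\big)-\partial\big(\Omega^-\setminus\{P_e:e\in Q_*\}\big).\label{eq:merge}
\end{align}

\begin{Theorem}\label{th:absorber}
There is a thin set $A$ of cells, disjoint from $R$, such that $A\cup L$ has a tiling for every divisible set $L\subseteq R$, including $L=\emptyset$.
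\end{Theorem}

\begin{proof}
Let $\kQ$ be as in Corollary \ref{cor:signed}, and treat repeated tiles as different members. We embed copies of the frame $\sF$ of Theorem \ref{th:exchange} in two rounds.

\smallskip
\noindent\textbf{First round.} For each $P\in\kQ$ we form a task in which $\langle Q_*\rangle$ is mapped onto $\langle P\rangle$. The cells of $Q_*$ are old and the other cells of $\bigcup\Omega^+$ are new.

We impose the following demands when $P$ is treated. Take any $Q\in\kQ$ that meets $P$, and any set of at most $b$ previously treated members of $\kQ$ that meet $Q$. Let $\sG$ be the subframe spanned by $P$, $Q$ and the copies of $\sF$ embedded at these members. We demand that the new copy of $\sF$ meets $\sG$ only in $\langle P\rangle$.

There are $\lesssim1$ demands, and each $\sG$ has bounded size. Under a random extension, each vector or node of $\sF$ outside $\langle Q_*\rangle$ is uniform on a set of size $\Omega(N)$. So each demand excludes a proportion $O(1/N)$ of the extensions, and at least half of the extensions meet all demands. Apply Lemma \ref{lem:embed} with $G=R\cup\bigcup\kQ$. For a cell $e$ of $P$, write $P[e]$ for the petal at $e$ in the copy embedded at $P$.

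Let $Q\in\kQ$, and let $\sigma$ assign to each cell $e$ of $Q$ a member $\sigma(e)$ of $\kQ$ containing $e$. We claim that $Q$ and the tiles $\sigma(e)[e]$ form a flower. Consider the distinct values $P$ of $\sigma$ in the order in which they were treated. The petals $P[e]$ with $\sigma(e)=P$ belong to a flower centred at $P$. So their spaces $Y_e$ are independent modulo the space of $P$, and their stems are disjoint and avoid $\langle P\rangle$. By our demands, the same holds with $\langle P\rangle$ replaced by the subframe spanned by $P$, $Q$ and the petals already considered. This proves (Fl1) and (Fl2).

\smallskip
\noindent\textbf{Second round.} For each pair $(Q,\sigma)$ we form a task in which the flower of Theorem \ref{th:exchange} is mapped onto the flower just described. The cells of the petals are old and the other cells of $\bigcup\Omega^+$ are new. This is a task by (E2). Each cell of $\sE$ lies in $\lesssim1$ petals $P[e]$, and each pair $(P,e)$ occurs in $\lesssim1$ pairs $(Q,\sigma)$. So Lemma \ref{lem:embed} applies with $M\lesssim1$, after we add the new cells of the first round to $G$.

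\smallskip
Let $\kN$ consist of the images of $\Omega^+\setminus\{Q_*\}$ from the first round and the images of $\Omega^-\setminus\{P_e:e\in Q_*\}$ from the second. In each task, these tiles partition the new cells. So the tiles of $\kN$ are pairwise disjoint, and their union $A$ is thin and disjoint from $R$.

Now let $L\subseteq R$ be divisible, and write $L=\partial\kQ^+-\partial\kQ^-$. Since $L\geq0$, for each cell $e$ there is an injection from the members of $\kQ^-$ containing $e$ to the members of $\kQ^+$ containing $e$. These injections give each $Q\in\kQ^-$ an assignment $\sigma_Q$, and no pair $(P,e)$ is used twice.

Rewrite $\partial P$ by \eqref{eq:split} for every $P\in\kQ^+$. The negative terms that this introduces lie in $\kN$, and the positive terms include all the petals $P[e]$. Next, for every $Q\in\kQ^-$, rewrite $\sum_e\partial(\sigma_Q(e)[e])-\partial Q$ by \eqref{eq:merge}, using the copy embedded for $(Q,\sigma_Q)$. Each embedded copy is used at most once. We arrive at
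\[ L=\partial\Phi-\partial\kN', \]
where $\Phi$ is a nonnegative integer vector and $\kN'\subseteq\kN$. Then $\Phi+(\kN\setminus\kN')$ is a tiling of $A\cup L$.
\end{proof}

\section{Fractional and Approximate Tilings}\label{sec:approx}

It remains to tile nearly all of $\mm-R-A$. The part left over must be much sparser than $R$, so we first correct the irregularity caused by removing $R$ and $A$. Let $m_j=\Theta(N^{t_j-t_s})$ be the number of leaves descending from a node of depth $j$. In particular $m_0=\Theta(D)$.

\begin{Lemma}\label{lem:inverse}
Every balanced vector $J$ equals $\partial w$ for a real vector $w$ with $\|w\|=O(\|J\|/D)$.
\end{Lemma}

\begin{proof}
For $t<k$ and a $t$-space $T$, let $\Psi_t(T)$ be the average of $\delta_{T,U}/\Delta$ over all $(k+t)$-spaces $U\supseteq T$. This defines a linear right inverse $\Psi_t$ of $W_t$. Fix a $k$-space $X$. There are $O(N^{t-i})$ spaces $T$ with $\dim(T\cap X)=i$, and for each of them a proportion $O(N^{i-k})$ of the spaces $U$ contain $X$. Hence $\Psi_t$ has operator norm $O(N^{t-k})$. Let $\Psi_k$ be the identity.

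Suppose that $J$ is balanced and vanishes at depths less than $j$. For a leaf $\ell$ whose path passes through the node $v$ of depth $j$, put $w(\ell,\cdot)=\Psi_{t_j}(J(v,\cdot))/m_j$. Then $\|w\|=O(\|J\|/D)$, and $\partial w$ agrees with $J$ at depth $j$. If $j\geq1$, then by \eqref{eq:balance} the vectors $J(v,\cdot)$ sum to zero over the children of any node of depth $j-1$. So $\partial w$ vanishes at depths less than $j$. Thus $J-\partial w$ is balanced, has norm $O(\|J\|)$, and vanishes at depths at most $j$. Repeating this for $j=0,\ldots,s$ proves the lemma.
\end{proof}

From now on let $J=\mm-R-A$, which is a nonnegative integer vector. Call a tile \emph{available} if $J$ is positive on all its cells.

\begin{Lemma}\label{lem:fractional}
There is a vector $w$ supported on the available tiles such that $0\leq w\leq2/m_0$ and $\|\partial w-J\|=O(N^{-1/3})$.
\end{Lemma}

\begin{proof}
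The vectors $\mm$ and $A$ are divisible, hence balanced. By (K4), $J$ satisfies \eqref{eq:balance} up to $O(d_jN^{-1/3})$. For $j=1,\ldots,s$ in turn, repair the equation for each $(u,T)$ by adding equal amounts at the cells $(v,T)\notin R\cup A$, where $v$ runs over the children of $u$. There are at least $d_j/2$ such cells, because $R\cup A$ is thin and $|\st(u,T)|=\Theta(d_j)$. So each amount is $O(N^{-1/3})$, and the equations for $j+1$ still hold up to $O(d_{j+1}N^{-1/3})$. We obtain a balanced vector $J'$ with the same support as $J$ and with $\|J'-J\|=O(N^{-1/3})$.

The constant vector $1/m_0$ on the tiles has boundary $\mm$. Indeed, both this boundary and $\mm$ are balanced and constant on each depth, and they agree at depth $0$. Put
\[ w_0(Q)=\frac1{m_0}\prod_{e\in Q}\frac{J(e)}{\mm(e)}. \]
This lies in $[2^{-b}/m_0,1/m_0]$ for available tiles and is zero for the others. By Corollary \ref{cor:codegree}, each cell lies in $o(D)$ tiles that have another cell in $R\cup A$. Hence $\rho_0:=J'-\partial w_0$ has norm $o(1)$. It is balanced and vanishes outside the support of $J$.

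Given a balanced vector $\rho_i$ that vanishes outside the support of $J$, write $\rho_i=\partial w'$ by Lemma \ref{lem:inverse}. Let $w_{i+1}$ be the restriction of $w'$ to the available tiles, and put $\rho_{i+1}=\rho_i-\partial w_{i+1}$. This vector is again balanced and vanishes outside the support of $J$. A cell in that support lies in $o(D)$ unavailable tiles, so $\|\rho_{i+1}\|\leq\|\rho_i\|/2$. Therefore $w=\sum_{i\geq0}w_i$ satisfies $\partial w=J'$ and $\|w-w_0\|=o(1/D)$, which gives the lemma.
\end{proof}

\begin{Theorem}\label{th:approx}
There is a set $L\subseteq R$ such that $\mm-A-L$ has a tiling.
\end{Theorem}

\begin{proof}
Replace each cell $e$ by $J(e)$ clones. Select each tile $Q$ independently with probability $m_0w(Q)/2$, and replace each cell of a selected tile by a uniformly random clone. This gives a $b$-uniform hypergraph on the clones. By Lemmas \ref{lem:fractional} and \ref{lem:tails}(2), we may fix an outcome in which every degree is $(1+O(N^{-1/3}))m_0/2$. Let $\Lambda=\Theta(D)$ be the maximum degree.

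Put $\gamma=1/k$. Since $N\leq D\leq N^{k-1}$, we have $\Lambda=\Omega(N)$ and $\Lambda^\gamma=o(N)$. By Corollary \ref{cor:codegree}, two clones lie in at most $\Lambda^{1-\gamma}$ common edges. For each face $f$, weight an edge by its number of clones of cells in $\st(f)$. This function is at most $b$ and has total weight $\Omega(N\Lambda)$. Theorem \ref{th:nibble} now gives a matching that covers all but a proportion $O(N^{-\varepsilon})$ of the clones in each star. Let $\Phi_1$ be the corresponding family of tiles. Then $Y=J-\partial\Phi_1$ is nonnegative and bounded, and its support is $O(N^{-\varepsilon})$-sparse.

For each cell $e$, form $Y(e)$ tasks that extend $e$ to a tile, with $e$ old and the other cells new. Permit the extensions that map all new cells into $R$. By (K2) we may take $\omega=\Theta(\theta^{b-1})$, and then $N^{-\varepsilon}=\theta^{2b}=o(\omega^2)$. Lemma \ref{lem:embed}, with $G$ the support of $Y$, gives a family $\Phi_2$ of tiles with $\partial\Phi_2=Y+R'$ for a subset $R'$ of $R$. So $\Phi_1+\Phi_2$ is a tiling of $\mm-A-L$, where $L=R\setminus R'$.
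\end{proof}

\section{Resolutions, Parallelisms and $q$-Matroids}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{th:main}]
We have seen that (A1) and (A2) are necessary. Suppose that they hold and that $n$ is large. Take $A$ and $L$ from Theorems \ref{th:absorber} and \ref{th:approx}. The vectors $\mm$, $A$ and $\mm-A-L$ are divisible, so $L$ is divisible. Hence $A\cup L$ has a tiling. Adding it to a tiling of $\mm-A-L$ gives a tiling of $\mm$, which yields a resolution by Lemma \ref{lem:translate}.
\end{proof}

In the corollaries below, $q$ and $k\geq2$ are fixed and $n$ is large in terms of $q$ and $k$ only. The first is the $q$-analogue of Baranyai's theorem.

\begin{Corollary}
The $k$-spaces of $\FF_q^n$ can be partitioned into spreads if and only if $k$ divides $n$. In particular, for every $q$, the lines of $\mathrm{PG}(d,q)$ admit a parallelism for all large odd $d$.
\end{Corollary}

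\begin{proof}
Take $s=1$ and $t_1=\lambda_1=1$. The pair $(1,1)$ is admissible if and only if $q^k-1$ divides $q^n-1$, that is, if and only if $k$ divides $n$.
\end{proof}

\begin{Corollary}\label{cor:large}
Let $1\leq t<k$, and let $\lambda$ be any positive integer, which may depend on $n$. A large set of $t$-$(n,k,\lambda)$ designs exists if and only if $(t,\lambda)$ is admissible and $\lambda$ divides $\qb{n-t}{k-t}$.
\end{Corollary}

\begin{proof}
The conditions are necessary, since a large set has $\qb{n-t}{k-t}/\lambda$ classes. For the converse, note that the admissible indices are the positive multiples of a single integer $\lambda^*$. It divides $\qb{n-t}{k-t}$, which is the index of the design $\kL_k(E)$. It also divides $\prod_{i=0}^t\qb{k-i}{t-i}$, so it takes only finitely many values as $n$ varies. Theorem \ref{th:main} therefore gives a large set of index $\lambda^*$. Merge its classes in groups of $\lambda/\lambda^*$.
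\end{proof}

\begin{Corollary}
Let $2\leq t<k$. There is an $S_q(t,k,n)$ that is a disjoint union of spreads if and only if $(t,1)$ is admissible and $k$ divides $n$. In that case $\kL_k(E)$ is a disjoint union of such systems.
\end{Corollary}

\begin{proof}
Necessity is clear. For sufficiency, take $(t_0,t_1,t_2)=(k,t,1)$ with all indices equal to $1$.
\end{proof}

The \emph{Grassmann graph} has vertex set $\kL_k(E)$, and two $k$-spaces are adjacent if they meet in dimension $k-1$.

\begin{Corollary}
If $(k-1,1)$ is admissible, then the Grassmann graph has chromatic number $(q^{n-k+1}-1)/(q-1)$.
\end{Corollary}

\begin{proof}
The $k$-spaces through a $(k-1)$-space form a clique of this size. By Corollary \ref{cor:large} there is a large set of systems $S_q(k-1,k,n)$, and it is a proper colouring with this many colours.
\end{proof}

We end by returning to $q$-matroids. It is shown in \cite{BCJ} that a family $\kH$ of proper subspaces of $E$, none containing another, is the family of hyperplanes of a $q$-matroid precisely when the following holds: for distinct $H_1,H_2\in\kH$ and any $1$-space $x$, some member of $\kH$ contains $(H_1\cap H_2)+x$. For $t<k<n$ an $S_q(t,k,n)$ has this property, because two of its blocks meet in dimension less than $t$. The resulting $q$-matroid is the $q$-perfect matroid design of rank $t+1$ constructed in \cite{BCIJS}.

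\begin{Corollary}
There are successively finer partitions of $\kL_k(E)$ into systems $S_q(t,k,n)$, for $t=k-1,\ldots,1$, if and only if $n\equiv k$ modulo $\mathrm{lcm}(1,\ldots,k)$. In that case $\kL_k(E)$ splits into hyperplane families of $q$-perfect matroid designs of rank $k$, each of these splits into such families of rank $k-1$, and so on down to rank $2$.
\end{Corollary}

\begin{proof}
If $(t,1)$ is admissible, then the condition for $i=t-1$ shows that $k-t+1$ divides $n-t+1$, and hence $n-k$. So the congruence is necessary. Conversely, it implies that $k-j$ divides $n-j$ for $0\leq j<k$. Then
\[ \qb{n-i}{t-i}\Big/\qb{k-i}{t-i}=\prod_{j=i}^{t-1}\frac{q^{n-j}-1}{q^{k-j}-1} \]
is an integer for all $0\leq i\leq t\leq k$. Apply Theorem \ref{th:main} with $s=k-1$, $t_j=k-j$ and $\lambda_j=1$.
\end{proof}

\begin{Remark}
The threshold $n_0$ given by the proof is very large and depends on $q$. Our results therefore say nothing about small cases such as $S_q(2,3,7)$, and they do not decide whether a parallelism exists for every multiple $n$ of $k$.
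\end{Remark}

\end{document}
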